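\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Explicit Certificates for the Stability Number\\
using Facial Reductions:\\
the de Klerk--Pasechnik Conjecture and its Sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
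The stable set problem asks for the largest number $\alpha$ of pairwise
nonadjacent nodes in a graph. De Klerk and Pasechnik relaxed its copositive
formulation to a hierarchy of semidefinite programs, SDP, with values
$\vartheta^{(0)}\ge\vartheta^{(1)}\ge\cdots\ge\alpha$. They conjectured in 2002
that $\vartheta^{(\alpha-1)}=\alpha$ for every graph.

The SDP that would certify this equality has no strictly feasible point.
Cliques of the complementary graph confine its blocks to proper faces of the
semidefinite cone. We select one ray in each face and show that the rays of
overlapping cliques combine to give the ray of their union, up to a nonnegative
term. Absorbing one node at a time then solves the SDP in closed form. This
proves the conjecture, even for the weaker hierarchy of Pe\~na, Vera and
Zuluaga. We also prove that the level cannot be lowered: for every
$\alpha\ge2$ there are arbitrarily large graphs with $n$ nodes, stability
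number $\alpha$, and $\vartheta^{(\alpha-2)}\ge n^{1/(2\alpha^2)}/14$. Thus the
worst case error drops from unbounded to zero in a single step.
\end{abstract}

\tableofcontents

\section{Introduction}

The stable set problem for a graph $G=(V,E)$, $V=\{1,\ldots,n\}$, is to find
the \emph{stability number} $\alpha=\alpha(G)$, the largest size of a set of
pairwise nonadjacent nodes. Let $A$ be the adjacency matrix of $G$, and put
\begin{equation}\label{eq:pt}
\sigma:=x_1+\cdots+x_n,\qquad p_t(x):=t\,x^\top(I+A)x-\sigma^2 .
\end{equation}
By the theorem of Motzkin and Straus \cite{MS}, $\alpha$ is the least $t$ for
which $p_t$ is nonnegative on $\R^n_+$. De Klerk and Pasechnik \cite{dKP}
replaced nonnegativity by a sufficient condition of Parrilo \cite{Par} and
obtained the upper bounds
\begin{equation}\label{eq:theta}
\vartheta^{(r)}(G):=\inf\Big\{t:\ \Big(\sum_{i}z_i^2\Big)^{r}
p_t(z_1^2,\ldots,z_n^2)\ \text{is a sum of squares}\Big\},
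\qquad r=0,1,\ldots
\end{equation}
Each bound is the value of a semidefinite program, SDP. They conjectured that
level $r=\alpha-1$ is always exact.

In this paper we determine the level at which \eqref{eq:theta} becomes exact in
the worst case. We prove the conjecture,
\begin{equation}\label{eq:upper}
\vartheta^{(\alpha-1)}(G)=\alpha\qquad\text{for every graph }G.
\end{equation}
For each $\alpha\ge2$, we also exhibit arbitrarily large graphs with stability
number $\alpha$ and
\begin{equation}\label{eq:lower}
\vartheta^{(\alpha-2)}(G)\ \ge\ \tfrac1{14}\,n^{1/(2\alpha^2)} .
\end{equation}

The obstacle to \eqref{eq:upper} is that $p_\alpha$ has zeros in the orthant,
namely the incidence vectors of the maximum stable sets. Theorems on strictly
positive forms therefore do not apply, and the SDP for a certificate violates
the Slater condition. Krislock and Wolkowicz \cite{KW} showed, for sensor
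network localization, that such a failure can be used to solve an SDP. Each
clique of their graph yields a face of the semidefinite cone, the faces of
overlapping cliques are combined by linear algebra, and the cliques are grown
until the solution can be written down. Our certificate has a similar structure, built on the
cliques of the complement of $G$, that is, with the stable sets. The face of a
stable set $T$ singles out a linear form $\delta_T$. The forms of overlapping
stable sets satisfy a linear relation, which lets us pass from sets of size
$s-1$ to sets of size $s$ at the cost of one factor $\sigma$. After $\alpha-1$
such steps nothing remains to be certified.

For \eqref{eq:lower} we use graphs in which the nodes of a random stable set
are nearly independent. On such a graph, a certificate of level $\alpha-2$
cannot detect that the stable sets stop growing at size $\alpha$.

\subsection{Related Work}

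The bound $\vartheta^{(0)}$ is Schrijver's strengthening \cite{Sch} of the
Lov\'asz theta number; see \cite{dKP}. Hierarchies based on $0$--$1$ variables,
such as those of Lov\'asz--Schrijver and Lasserre, are exact after at most
$\alpha$ steps \cite{LS,Lau}. For \eqref{eq:theta}, de Klerk and Pasechnik
proved \eqref{eq:upper} when $\alpha\le2$, and showed that
$\lfloor\vartheta^{(r)}\rfloor=\alpha$ for $r\ge\alpha^2$. Pe\~na, Vera and
Zuluaga \cite{PVZ} introduced weaker bounds $\nu^{(r)}\ge\vartheta^{(r)}$ and
treated $\alpha\le6$. Gvozdenovi\'c and Laurent \cite{GL} treated $\alpha\le8$.

Laurent and Vargas \cite{LV1} proved that some finite level is exact when $G$
has no critical edges. In \cite{LV2} they used the zeros of $p_\alpha$ to
restrict the kernels of certificates at levels $0$ and $1$; the first part of
our Theorem~\ref{thm:face} is the same observation at a general level.
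Schweighofer and Vargas \cite{SV} proved that some finite level of
\eqref{eq:theta} is exact for every graph, without a bound on that level. The
results in \cite{GL,SV} are the strongest towards \eqref{eq:upper} that we
know of.

In the other direction, Vargas, Vera and Dickinson \cite{VVD} give graphs that
need $\alpha-1$ levels in related hierarchies with restricted certificates. For
$\alpha=2$, it is classical that theta numbers can grow like a power of $n$;
see \cite{Alon}. We know of no earlier result showing, for every $\alpha$, that
the full hierarchy \eqref{eq:theta} needs $\alpha-1$ levels, or that its error
one level earlier is unbounded.

Several of our tools come from elsewhere. The count in Lemma~\ref{lem:count} is
the one behind the Moon--Moser inequality for numbers of cliques \cite{MM}, and
Theorem~\ref{thm:absorb} can be read as a weighted form of that inequality in
which the Cauchy--Schwarz step is replaced by explicit squares. The graphs in
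\eqref{eq:lower} are complements of the clique-free pseudorandom graphs of
Bishnoi, Ihringer and Pepe \cite{BIP}, which refine a construction of Alon and
Krivelevich \cite{AK}. Lemma~\ref{lem:swap} is a version of the expansion of
swap walks in high dimensional expanders \cite{AJT,DD}. Our dual functional is
modelled on those used for the planted clique problem \cite{FK,MPW}. We include
proofs of the versions that we need.

\subsection{Outline}

Notation is collected in Section~\ref{sect:prel}. Section~\ref{sect:fr}
develops the facial reduction: the face of one stable set is described in
Theorem~\ref{thm:face}; overlapping stable sets are treated in
Lemma~\ref{lem:overlap}; and node absorption is in Theorem~\ref{thm:absorb}.
Section~\ref{sect:cert} assembles the certificate. The conjecture is
Theorem~\ref{thm:main}, and a bound for the lower levels is
Theorem~\ref{thm:levels}. The lower bound \eqref{eq:lower} is
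Theorem~\ref{thm:sharp} in Section~\ref{sect:sharp}. We conclude in
Section~\ref{sect:concl}.

\subsection{Preliminaries}\label{sect:prel}

All graphs are finite and simple. We write $N[v]$ for the set consisting of the
node $v$ and its neighbors, and $N[T]:=\bigcup_{v\in T}N[v]$. The family of
stable sets of size $s$ is $\II_s$. For a stable set $T$, the nodes in
$V_T:=V\setminus N[T]$ are called \emph{free}; they are exactly the nodes whose
addition to $T$ gives a larger stable set. The subgraph induced on $V_T$ is
$G_T$. We abbreviate $T\cup\{v\}$ and $T\setminus\{v\}$ to $T+v$ and $T-v$.

The incidence vector of $S\subseteq V$ is $\chi^S$, and
$x_S:=\prod_{i\in S}x_i$. A general monomial is written $x^\beta$, with degree
$|\beta|$ and support $\supp\beta$. For a stable set $T$ we use the linear forms
\begin{equation}\label{eq:forms}
\ell_T:=\sum_{v\in V_T}x_v,\qquad
m_T:=\sum_{v:\ |N[v]\cap T|\ge2}x_v .
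\end{equation}

The cone of $n\times n$ positive semidefinite matrices is $\mathcal S^n_+$. Its
faces are the sets $\{P\succeq0:\ P\LL=\{0\}\}$, where $\LL$ is a subspace of
$\R^n$.

\begin{defi}
For $d\ge2$, let $\QQ_d$ be the convex cone of the forms
\begin{equation}\label{eq:Q}
\sum_{|\beta|=d-2}x^\beta\,(x^\top P_\beta x)+\sum_{|\gamma|=d}a_\gamma x^\gamma,
\qquad P_\beta\succeq0,\quad a_\gamma\ge0 .
\end{equation}
The bounds of \cite{PVZ} are
$\nu^{(r)}(G):=\inf\{t:\ \sigma^rp_t\in\QQ_{r+2}\}$.
\end{defi}

The substitution $x_i=z_i^2$ turns \eqref{eq:Q} into a sum of squares. Also,
$p_t(\chi^S)=\alpha(t-\alpha)$ for $S\in\II_\alpha$. Hence
\begin{equation}\label{eq:sandwich}
\alpha\le\vartheta^{(r)}(G)\le\nu^{(r)}(G).
\end{equation}
We have $x_i\QQ_d\subseteq\QQ_{d+1}$, and multiplying a certificate by $\sigma$
shows that both sequences are nonincreasing in $r$. For the lower bound we need
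the following standard description of the certificates in \eqref{eq:theta}.

\begin{lem}[\cite{ZVP}]\label{lem:parity}
Let $p$ be a form of degree $d$ such that $p(z_1^2,\ldots,z_n^2)$ is a sum of
squares. Then $p$ is a sum of terms $x_Tg^2$, where $T\subseteq V$ and $g$ is a
form with $|T|+2\deg g=d$.
\end{lem}

\begin{proof}
Write $p(z_1^2,\ldots,z_n^2)=\sum_jg_j(z)^2$. Each $g_j$ is a form of degree
$d$. Sorting its monomials by the set of variables with odd exponent gives
$g_j=\sum_Tz_T\,g_{j,T}(z_1^2,\ldots,z_n^2)$. Now average over all sign changes
of the $z_i$. The cross terms vanish, and we get $p=\sum_{j,T}x_T\,g_{j,T}^2$.
\end{proof}

\section{Facial Reduction using Stable Sets}\label{sect:fr}

We look for a representation of $\sigma^rp_\alpha$ in the form \eqref{eq:Q}. We
start with a counting lemma that relates stable sets of consecutive sizes.

\begin{lem}\label{lem:count}
Let $s\ge1$.
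\begin{enumerate}
\item For any polynomials $\varphi_{T,v}$, indexed by $T\in\II_{s-1}$ and
$v\in V_T$,
\begin{equation}\label{eq:double}
\sum_{T\in\II_{s-1}}x_T\sum_{v\in V_T}x_v\,\varphi_{T,v}
=\sum_{S\in\II_s}x_S\sum_{v\in S}\varphi_{S-v,\,v}.
\end{equation}
\item For every $S\in\II_s$,
\begin{equation}\label{eq:ell}
\sum_{v\in S}\ell_{S-v}=(s-1)\ell_S+\sigma-m_S .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The map $(T,v)\mapsto(T+v,v)$ is a bijection between the index sets on the two
sides of \eqref{eq:double}.

For \eqref{eq:ell}, compare the coefficients of a variable $x_u$. The node $u$
is free for $S-v$ if and only if $N[u]\cap S\subseteq\{v\}$. So the coefficient
on the left is $s$, $1$ or $0$, according as $|N[u]\cap S|$ is $0$, $1$ or at
least $2$. By \eqref{eq:forms}, the same is true on the right.
\end{proof}

\subsection{Single Stable Set Facial Reduction}

For a stable set $T$, define a subspace and the corresponding face of
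$\mathcal S^n_+$ by
\[
\LL_T:=\spn\{\chi^S:\ T\subseteq S\in\II_\alpha\},\qquad
\FF_T:=\{P\succeq0:\ P\LL_T=\{0\}\}.
\]
Given a real parameter $t$, we also define the linear form
\begin{equation}\label{eq:delta}
\delta_T:=t\,\ell_T-(t-|T|)\,\sigma .
\end{equation}
Its coefficient vector $d_T$ has entries $|T|$ on $V_T$ and $|T|-t$ on $N[T]$.

\begin{thm}\label{thm:face}
Let $t=\alpha$, and let $T$ be a stable set.
\begin{enumerate}
\item In every representation \eqref{eq:Q} of $\sigma^rp_\alpha$, we have
$P_\beta\in\FF_T$ whenever $\supp\beta=T$.
\item The matrix $d_Td_T^\top$ belongs to $\FF_T$.
\item Suppose that $0<|T|<\alpha$ and that $T$ lies in a maximum stable set. If
$dd^\top\in\FF_T$, where $d$ is constant on $N[T]$ and constant on $V_T$, then
$d$ is a multiple of $d_T$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $T\subseteq S\in\II_\alpha$. At $x=\chi^S$ the form $\sigma^rp_\alpha$
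vanishes, all the terms of \eqref{eq:Q} are nonnegative, and $x^\beta=1$ if
$\supp\beta=T$. Hence $(\chi^S)^\top P_\beta\chi^S=0$, and so
$P_\beta\chi^S=0$. This proves Part~1.

The set $S$ has $|T|$ nodes in $N[T]$ and $\alpha-|T|$ nodes in $V_T$. A vector
with entries $a$ on $N[T]$ and $b$ on $V_T$ is therefore orthogonal to $\chi^S$
if and only if
\[
a|T|+b(\alpha-|T|)=0 .
\]
The solutions are the multiples of $(a,b)=(|T|-\alpha,|T|)$. Parts~2 and~3
follow.
\end{proof}

\begin{remark}
Part~1 shows that strict feasibility fails at every level. Part~3 says that, if
the block of $T$ is only to distinguish free nodes from the others, then the
face leaves a single ray. This reduces a matrix variable to one nonnegative
scalar, the multiplier of $\delta_T^2$. The ray can be written down without
finding any maximum stable set. We show next that these rays are enough.
\end{remark}

\subsection{Overlapping Stable Sets and Node Absorption}

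A stable set of size $s\ge2$ is the union of its $s$ subsets of size $s-1$.
Their forms add up to a multiple of the form of the union, apart from a term of
known sign. In this subsection $t$ is any real number.

\begin{lem}\label{lem:overlap}
For $s\ge2$ and $S\in\II_s$,
\[
\sum_{v\in S}\delta_{S-v}=(s-1)\,\delta_S-t\,m_S .
\]
\end{lem}

\begin{proof}
By \eqref{eq:delta} and \eqref{eq:ell}, the left side equals
\[
t(s-1)\ell_S+\big(t-s(t-s+1)\big)\sigma-t\,m_S .
\]
It remains to note that $t-s(t-s+1)=-(s-1)(t-s)$.
\end{proof}

We collect the stable sets of each size into two forms of degree $s+1$:
\begin{equation}\label{eq:FH}
F_s:=-\sum_{S\in\II_s}x_S\,\delta_S\quad(s\ge1),\qquad
H_s:=\sum_{T\in\II_{s-1}}x_T\,\delta_T^2+t^2\sum_{S\in\II_s}x_S\,m_S\quad(s\ge2).
\end{equation}
Clearly $H_s\in\QQ_{s+1}$. The form $F_s$ will be the part that is not yet
certified when the stable sets have reached size $s$. Since
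$\sigma-\ell_{\{v\}}$ is the $v$th entry of $(I+A)x$, we start from
\begin{equation}\label{eq:F1}
F_1=\sum_{v\in V}x_v\big((t-1)\sigma-t\,\ell_{\{v\}}\big)=p_t .
\end{equation}
The following identity is the main step of the construction.

\begin{thm}\label{thm:absorb}
For every $s\ge2$,
\begin{equation}\label{eq:absorb}
(t-s+1)\,\sigma F_{s-1}=H_s+(s-1)\,t\,F_s .
\end{equation}
\end{thm}

\begin{proof}
For $T\in\II_{s-1}$, expanding one factor of $\delta_T^2$ gives
$\delta_T^2=t\,\ell_T\delta_T-(t-s+1)\sigma\delta_T$. Therefore
\[
\sum_{T\in\II_{s-1}}x_T\delta_T^2
=t\sum_{T\in\II_{s-1}}x_T\ell_T\delta_T+(t-s+1)\,\sigma F_{s-1}.
\]
We apply \eqref{eq:double} with $\varphi_{T,v}=\delta_T$, and then
Lemma~\ref{lem:overlap}, to get
\[
\sum_{T\in\II_{s-1}}x_T\ell_T\delta_T
=\sum_{S\in\II_s}x_S\sum_{v\in S}\delta_{S-v}
=-(s-1)F_s-t\sum_{S\in\II_s}x_Sm_S .
\]
Substituting the second equation into the first yields \eqref{eq:absorb}.
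\end{proof}

\begin{cor}\label{cor:unroll}
Let $r\ge1$ and $t>r$, and define the positive numbers
\begin{equation}\label{eq:c}
c_s:=\frac{(s-2)!\;t^{s-2}}{(t-1)(t-2)\cdots(t-s+1)},\qquad 2\le s\le r+1 .
\end{equation}
Then
\begin{equation}\label{eq:unroll}
\sigma^rp_t=\sum_{s=2}^{r+1}c_s\,\sigma^{r+1-s}H_s+r\,t\,c_{r+1}F_{r+1}.
\end{equation}
In particular, if $F_{r+1}\in\QQ_{r+2}$, then $\nu^{(r)}(G)\le t$.
\end{cor}

\begin{proof}
For $r=1$ this is \eqref{eq:absorb} with $s=2$, by \eqref{eq:F1}. Suppose that
\eqref{eq:unroll} holds for $r$ and that $t>r+1$. Multiply it by $\sigma$.
Since $c_{r+2}=r\,t\,c_{r+1}/(t-r-1)$, equation \eqref{eq:absorb} with $s=r+2$
turns the last term into
\[
r\,t\,c_{r+1}\,\sigma F_{r+1}=c_{r+2}H_{r+2}+(r+1)\,t\,c_{r+2}F_{r+2}.
\]
This completes the induction. The final statement holds because
$\sigma^{r+1-s}H_s\in\QQ_{r+2}$.
\end{proof}

\section{The Explicit Certificate}\label{sect:cert}

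\subsection{Exactness at Level $\alpha-1$}

We now absorb nodes until the stable sets are maximum.

\begin{thm}\label{thm:main}
Let $G$ be a graph with stability number $\alpha\ge1$. Then
\[
\vartheta^{(r)}(G)=\nu^{(r)}(G)=\alpha\qquad\text{for all }r\ge\alpha-1 .
\]
More precisely, with $\delta_T=\alpha\ell_T-(\alpha-|T|)\sigma$,
\begin{equation}\label{eq:cert}
\sigma^{\alpha-1}p_\alpha=\sum_{s=2}^{\alpha}
\frac{(s-2)!\,(\alpha-s)!\,\alpha^{s-2}}{(\alpha-1)!}\;\sigma^{\alpha-s}
\Bigg(\sum_{T\in\II_{s-1}}x_T\,\delta_T^2
+\alpha^2\sum_{S\in\II_s}x_S\,m_S\Bigg).
\end{equation}
\end{thm}

\begin{proof}
If $\alpha=1$, then $G$ is complete and $p_1=0$, so \eqref{eq:cert} holds with
an empty sum. Let $\alpha\ge2$, and take $t=\alpha$ and $r=\alpha-1$ in
Corollary~\ref{cor:unroll}. A set $S\in\II_\alpha$ has no free nodes, so
$\ell_S=0$. Since also $t-|S|=0$, we have $\delta_S=0$. Hence $F_\alpha=0$, and
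\eqref{eq:unroll} becomes \eqref{eq:cert}.

In both cases $\sigma^{\alpha-1}p_\alpha\in\QQ_{\alpha+1}$, so
$\nu^{(\alpha-1)}(G)\le\alpha$. The theorem follows from \eqref{eq:sandwich}
and monotonicity in $r$.
\end{proof}

\begin{remark}
The certificate has rational coefficients, and its multipliers depend only on
$\alpha$. For the $5$-cycle, with indices modulo $5$, it reads
\[
\sigma\,p_2=\sum_{i}x_i\,(x_{i+2}+x_{i+3}-x_{i-1}-x_i-x_{i+1})^2
+4\sum_ix_{i-1}x_ix_{i+1},
\]
which is Parrilo's certificate for the Horn matrix \cite{Par}. For every graph
with $\alpha=3$ it reads $\sigma^2p_3=\frac12\sigma H_2+\frac32H_3$.
\end{remark}

\subsection{Bounds at the Lower Levels}

We can also stop absorbing early and finish each stable set with a certificate
of level $0$. Gvozdenovi\'c and Laurent \cite{GL} proved the resulting
inequality for $\vartheta^{(r)}$ when $r\le6$, and when $r=7=\alpha-1$. We set
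$\nu^{(0)}:=0$ for the graph with no nodes.

\begin{thm}\label{thm:levels}
For every graph $G$ and every $1\le r\le\alpha-1$,
\[
\vartheta^{(r)}(G)\le\nu^{(r)}(G)\le r+\max_{T\in\II_r}\nu^{(0)}(G_T).
\]
\end{thm}

\begin{proof}
Let $\tau$ be any number larger than the maximum, and put $t:=r+\tau$. Since
$r<\alpha$, some $G_T$ has a node, so $\tau>1$. For $T\in\II_r$, let $q_T$ be
the form \eqref{eq:pt} of the graph $G_T$ with parameter $\tau$. Increasing the
parameter in \eqref{eq:pt} adds a form with nonnegative coefficients, so
$q_T\in\QQ_2$. Equation \eqref{eq:F1} for $G_T$ says that
\[
q_T=\sum_{v\in V_T}x_v\big((\tau-1)\ell_T-\tau\,\ell_{T+v}\big).
\]
Both parts of Lemma~\ref{lem:count}, with $s=r+1$, now give
\begin{align*}
\sum_{T\in\II_r}x_T\,q_T
&=\sum_{S\in\II_{r+1}}x_S\Big((\tau-1)(r\ell_S+\sigma-m_S)-\tau(r+1)\ell_S\Big)\\
&=\sum_{S\in\II_{r+1}}x_S\Big((t-r-1)\sigma-t\,\ell_S-(\tau-1)m_S\Big)\\
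&=F_{r+1}-(\tau-1)\sum_{S\in\II_{r+1}}x_Sm_S .
\end{align*}
Thus $F_{r+1}\in\QQ_{r+2}$, and Corollary~\ref{cor:unroll} gives
$\nu^{(r)}(G)\le r+\tau$. Finally, let $\tau$ decrease to the maximum.
\end{proof}

\section{Unbounded Error at Level $\alpha-2$}\label{sect:sharp}

The certificate \eqref{eq:cert} uses only squares of linear forms. By
Lemma~\ref{lem:parity}, the hierarchy \eqref{eq:theta} may also use squares of
higher degree. We now show that, in the worst case, these do not save a single
level. Throughout this section $\alpha\ge2$.

\subsection{Mixing Graphs}

Suppose that $G$ satisfies the regularity condition
\begin{equation}\label{eq:reg}
|V_T|=n_j\ge1\qquad\text{for all }T\in\II_j,\quad 0\le j\le\alpha-1 .
\end{equation}
Let $T\in\II_j$ and $j+k\le\alpha$. A \emph{random extension} of $T$ of length
$k$ is a tuple $(v_1,\ldots,v_k)$ in which each $v_i$ is chosen uniformly from
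the free nodes of $T+v_1+\cdots+v_{i-1}$. Every tuple that extends $T$ to a
stable set of size $j+k$ has the same probability,
$1/(n_jn_{j+1}\cdots n_{j+k-1})$. The distribution is therefore invariant under
permutations of the coordinates. It follows that any subtuple is a random
extension of $T$. It also follows that, given a subtuple, the remaining
coordinates form a random extension of the union of $T$ and that subtuple.

\begin{defi}
Let $\lambda>0$. The graph $G$ is \emph{$\lambda$-mixing} if it satisfies
\eqref{eq:reg} and the following holds. For every stable set $T$ with
$|T|\le\alpha-2$ and all $f,g:V_T\to\R$, a random extension $(u,v)$ of $T$
satisfies
\[
\big|\E[f(u)g(v)]-\E f(u)\,\E g(v)\big|
\le\lambda\,\big(\E f(u)^2\big)^{1/2}\big(\E g(v)^2\big)^{1/2}.
\]
\end{defi}

This property passes from single nodes to tuples.

\begin{lem}\label{lem:swap}
Let $G$ be $\lambda$-mixing, let $T$ be stable, and let $a,b\ge0$ satisfy
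$|T|+a+b\le\alpha$. Let $(\bu,\bv)$ be a random extension of $T$, split into
parts of lengths $a$ and $b$. Then, for all real functions $f$ and $g$,
\[
\big|\E[f(\bu)g(\bv)]-\E f(\bu)\,\E g(\bv)\big|
\le ab\lambda\,\big(\E f(\bu)^2\big)^{1/2}\big(\E g(\bv)^2\big)^{1/2}.
\]
\end{lem}

\begin{proof}
The left side is zero if $ab=0$. For $a,b\ge1$, let $\rho(a,b)$ be the least
constant that can replace $ab\lambda$ for all admissible $T,f,g$. Then
$\rho(a,b)=\rho(b,a)$ and $\rho(1,1)\le\lambda$.

Let $a\ge2$, and normalize so that $\E f^2=\E g^2=1$. Let $u_1$ be the first
coordinate of $\bu$, and put $f_1:=\E[f\mid u_1]$ and $g_1:=\E[g\mid u_1]$.
Given $u_1$, the other coordinates form a random extension of $T+u_1$. Hence
\[
\big|\E[fg\mid u_1]-f_1g_1\big|
\le\rho(a-1,b)\,\E[f^2\mid u_1]^{1/2}\,\E[g^2\mid u_1]^{1/2}.
\]
Averaging and using the Cauchy--Schwarz inequality, we get
$|\E[fg]-\E[f_1g_1]|\le\rho(a-1,b)$. Next,
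$\E[f_1g_1]=\E[f_1(u_1)g(\bv)]$, the tuple $(u_1,\bv)$ is a random extension of
$T$, and $\E f_1^2\le1$. So $|\E[f_1g_1]-\E f\,\E g|\le\rho(1,b)$.

We have shown that $\rho(a,b)\le\rho(a-1,b)+\rho(1,b)$. Consequently,
$\rho(a,b)\le a\rho(1,b)=a\rho(b,1)\le ab\lambda$.
\end{proof}

\subsection{A Dual Feasible Functional}

Let $G$ satisfy \eqref{eq:reg}, and fix $\kappa\ge1$. For $S\subseteq V$, put
\[
w(S):=\frac{\kappa^{|S|}}{n_0n_1\cdots n_{|S|-1}}\quad\text{if $S$ is stable},
\qquad w(S):=0\quad\text{otherwise},
\]
with $w(\emptyset)=1$. Define a linear functional on polynomials by
$L(x^\beta):=w(\supp\beta)$. In degrees up to $\alpha$, it imitates the moments
of a random stable set whose size has a Poisson distribution with mean
$\kappa$.

\begin{lem}\label{lem:psd}
Let $G$ be $\lambda$-mixing, and suppose that $\lambda(8\kappa)^\alpha\le1$.
Then $L(x_Tg^2)\ge0$ for every $T\subseteq V$ and every polynomial $g$ with
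$|T|+2\deg g\le\alpha$.
\end{lem}

\begin{proof}
The claim is clear if $T$ is not stable or if $g$ is constant. So let $T$ be
stable and $s:=\deg g\ge1$. Put
\[
\XX:=\{X\subseteq V_T:\ X\text{ stable},\ |X|\le s\},\qquad
\omega(X):=w(T\cup X)/w(T)\quad(X\subseteq V_T).
\]
We have $L(x_Tx^\beta x^\gamma)=w(T\cup\supp\beta\cup\supp\gamma)$. Thus we do
not change $L(x_Tg^2)$ if we delete from $g$ the monomials $x^\beta$ for which
$T\cup\supp\beta$ is not stable, and replace each of the others by
$x_{(\supp\beta)\setminus T}$. We may therefore assume that
$g=\sum_{X\in\XX}f(X)x_X$, and we must show that
\[
\Lambda:=\sum_{X,Y\in\XX}\omega(X\cup Y)f(X)f(Y)\ \ge\ 0 .
\]

Group the pairs $(X,Y)$ with stable union according to $C=X\cap Y$,
$a=|X\setminus C|$ and $b=|Y\setminus C|$. Note that
$|T|+|C|+a+b\le|T|+2s\le\alpha$. Let $(\bu,\bv)$ be a random extension of
$T\cup C$ with parts of lengths $a$ and $b$. Each pair in the group equals
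$(C\cup\bu,C\cup\bv)$ for exactly $a!\,b!$ outcomes. Moreover,
$\omega(X\cup Y)$ is $\omega(C)\kappa^{a+b}$ times the probability of one
outcome. Hence
\begin{equation}\label{eq:Lambda}
\Lambda=\sum_{C\in\XX}\omega(C)\sum_{a,b=0}^{s-|C|}
\frac{\kappa^{a+b}}{a!\,b!}\;\E\big[f(C\cup\bu)f(C\cup\bv)\big].
\end{equation}

Give $\R^{\XX}$ the norm $\|f\|^2:=\sum_{C\in\XX}\omega(C)f(C)^2$. Define a
linear operator $D$ on this space by $(Df)(C):=\kappa\,\E f(C+v)$ for $|C|<s$,
where $v$ is uniform on $V_{T\cup C}$, and by $(Df)(C):=0$ for $|C|=s$. For
$a\le s-|C|$, and a random extension $\bu$ of $T\cup C$ of length $a$, we have
\[
(D^af)(C)=\kappa^a\,\E f(C\cup\bu),\qquad\text{and we put}\quad
h_a(C):=\kappa^a\big(\E f(C\cup\bu)^2\big)^{1/2}.
\]
For $a>s-|C|$ we have $(D^af)(C)=0$, and we put $h_a(C):=0$. In particular,
$D^{s+1}=0$ and $|D^af|\le h_a$ pointwise. A set $X\in\XX$ can be split into a
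set $C$ and an ordered $a$-tuple in at most $s^a$ ways. Therefore
\begin{equation}\label{eq:ha}
\|D^af\|^2\le\|h_a\|^2
=\kappa^a\sum_{(C,\bu)}\omega(C\cup\bu)f(C\cup\bu)^2
\le(\kappa s)^a\|f\|^2,
\end{equation}
where the sum runs over all such splittings of all $X\in\XX$.

We now apply Lemma~\ref{lem:swap} to each expectation in \eqref{eq:Lambda}. For
fixed $C$, the products of the means add up to
$\big(\sum_a(D^af)(C)/a!\big)^2$. The error bounds add up to
$\lambda\big(\sum_aa\,h_a(C)/a!\big)^2$. Thus
\begin{equation}\label{eq:split}
\Lambda\ \ge\ \|\exp(D)f\|^2
-\lambda\,\Big\|\sum_{a=1}^s\frac{h_a}{(a-1)!}\Big\|^2 .
\end{equation}
Since \eqref{eq:ha} holds for every $f$, and $\kappa\ge1$, we have
\[
\|\exp(-D)\|\le\sum_{a=0}^s\frac{(\kappa s)^{a/2}}{a!}\le\kappa^{s/2}e^{\sqrt s},
\qquad
\Big\|\sum_{a=1}^s\frac{h_a}{(a-1)!}\Big\|\le\kappa^{s/2}\sqrt s\,e^{\sqrt s}\,\|f\| .
\]
The first of these gives $\|f\|\le\kappa^{s/2}e^{\sqrt s}\|\exp(D)f\|$. So
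\eqref{eq:split} implies
\[
\Lambda\ \ge\ \big(1-\lambda\,\kappa^{2s}\,s\,e^{4\sqrt s}\big)\,\|\exp(D)f\|^2 .
\]
Finally, $\ln s\le2(\sqrt s-1)\le4(s-\sqrt s)$, so
$s\,e^{4\sqrt s}\le e^{4s}\le8^{2s}$. As $2s\le\alpha$, the factor in
parentheses is at least $1-\lambda(8\kappa)^\alpha\ge0$.
\end{proof}

\begin{thm}\label{thm:mixing}
If $G$ is $\lambda$-mixing and has stability number $\alpha\ge2$, then
\[
\vartheta^{(\alpha-2)}(G)\ \ge\ \tfrac18\,\lambda^{-1/\alpha}.
\]
\end{thm}

\begin{proof}
Put $\kappa:=\frac18\lambda^{-1/\alpha}$. By \eqref{eq:sandwich} we may assume
that $\kappa\ge1$. Let $t$ be feasible in \eqref{eq:theta} for $r=\alpha-2$.
Lemmas~\ref{lem:parity} and~\ref{lem:psd} give $L(\sigma^{\alpha-2}p_t)\ge0$.
The functional $L$ vanishes on multiples of $x_ux_v$ when $uv\in E$, and it
does not distinguish $x_v^2$ from $x_v$. Hence
$L\big(\sigma^{\alpha-2}x^\top(I+A)x\big)=L(\sigma^{\alpha-1})$, and we obtain
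\[
t\,L(\sigma^{\alpha-1})\ \ge\ L(\sigma^\alpha).
\]
Let $x^\beta$ have degree $\alpha-1$ and stable support $S$. Each of the
$n_{|S|}$ free nodes $v$ of $S$ has $L(x^\beta x_v)=\kappa\,w(S)/n_{|S|}$. Since
$L$ is nonnegative on monomials, $L(x^\beta\sigma)\ge\kappa L(x^\beta)$. The
same inequality is trivial when the support is not stable. Summing over the
monomials of $\sigma^{\alpha-1}$ gives
$L(\sigma^\alpha)\ge\kappa L(\sigma^{\alpha-1})>0$. Therefore $t\ge\kappa$.
\end{proof}

\subsection{Graphs from Finite Quadratic Spaces}

Let $q$ be an odd prime power and let $\varepsilon\in\F_q$ be a nonsquare.
Equip $\F_q^{\alpha+1}$ with the bilinear form
\[
\langle y,y'\rangle:=y_1y_1'+\cdots+y_\alpha y_\alpha'
+\varepsilon\,y_{\alpha+1}y_{\alpha+1}' .
\]
The nodes of the graph $G_{\alpha,q}$ are the lines through the origin that
contain a vector $y$ with $\langle y,y\rangle=1$. Two distinct nodes are
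adjacent when they are \emph{not} orthogonal; cf.\ \cite{BIP}.

We use one classical fact \cite[Theorems 6.26 and 6.27]{LN}. In a nondegenerate
symmetric bilinear space of dimension $k$ over $\F_q$, the number of solutions
of $\langle y,y\rangle=1$ is
\begin{equation}\label{eq:LN}
q^{k-1}\pm q^{\lfloor(k-1)/2\rfloor}.
\end{equation}
The sign depends only on $q$, $k$ and the discriminant, which is the Gram
determinant of a basis modulo nonzero squares.

\begin{lem}\label{lem:graph}
The graph $G_{\alpha,q}$ has stability number $\alpha$, has between
$q^\alpha/3$ and $q^\alpha$ nodes, and is $(3/\sqrt q)$-mixing.
\end{lem}

\begin{proof}
A stable set is spanned by an orthonormal family, one vector for each node. A
stable set of size $\alpha+1$ would give a basis with Gram determinant $1$,
whereas the discriminant is $\varepsilon$. So there is no such set.

Let $T\in\II_j$, where $j\le\alpha-1$, and let $W$ be the orthogonal complement
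of its span. Then $W$ is nondegenerate, with dimension $k=\alpha+1-j\ge2$ and
discriminant $\varepsilon$. The free nodes of $T$ are exactly the nodes
contained in $W$. Each of them contains two solutions of
$\langle y,y\rangle=1$. By \eqref{eq:LN}, their number $n_j$ depends only on
$j$. Since $\lfloor(k-1)/2\rfloor\le k-2$ and $q\ge3$, we have
\begin{equation}\label{eq:nj}
\tfrac13\,q^{\alpha-j}\le n_j\le q^{\alpha-j}.
\end{equation}
Thus every stable set of size less than $\alpha$ can be extended, and the
stability number is $\alpha$. We have also proved \eqref{eq:reg} and, with
$j=0$, the bounds on the number of nodes.

Now let $j\le\alpha-2$, so that $k\ge3$. Let $B$ be the symmetric $0$--$1$
matrix, indexed by \emph{all} the lines of $W$, whose entry is $1$ when the two
lines (equal or not) are orthogonal. In $W$ there are $(q^{k-1}-1)/(q-1)$ lines
orthogonal to a given line, and $(q^{k-2}-1)/(q-1)$ lines orthogonal to two
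given distinct lines. So, with $J$ the matrix of ones,
\[
B^2=q^{k-2}I+\frac{q^{k-2}-1}{q-1}\,J .
\]
Let $f,g:V_T\to\R$, and let $(u,v)$ be a random extension of $T$. Subtracting
the mean from $f$ preserves the covariance and does not increase $\E f^2$, so we
may assume that $\E f=0$. Extend $f$ and $g$ by zero to all the lines of $W$.
Then $Jf=0$, and hence $\|Bf\|_2=q^{(k-2)/2}\|f\|_2$. No node is orthogonal to
itself, so
\[
\big|\E[f(u)g(v)]\big|=\frac{|g^\top Bf|}{n_jn_{j+1}}
\le\frac{q^{(k-2)/2}}{n_{j+1}}\,(\E f^2)^{1/2}(\E g^2)^{1/2}.
\]
By \eqref{eq:nj}, $n_{j+1}\ge q^{k-2}/3$. The factor in front is therefore at
most $3q^{-(k-2)/2}\le3/\sqrt q$.
\end{proof}

\begin{thm}\label{thm:sharp}
Let $\alpha\ge2$, let $q$ be an odd prime power, and let $n$ be the number of
nodes of $G=G_{\alpha,q}$. Then $\alpha(G)=\alpha$, and
\[
\nu^{(\alpha-2)}(G)\ \ge\ \vartheta^{(\alpha-2)}(G)
\ \ge\ \tfrac1{14}\,q^{1/(2\alpha)}
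\ \ge\ \tfrac1{14}\,n^{1/(2\alpha^2)} .
\]
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:mixing} with $\lambda=3/\sqrt q$, as
Lemma~\ref{lem:graph} permits. Then use
$8\cdot3^{1/\alpha}\le8\sqrt3<14$ and $n\le q^\alpha$.
\end{proof}

\begin{cor}\label{cor:final}
For all $\alpha\ge1$ and $r\ge0$,
\[
\sup\big\{\vartheta^{(r)}(G):\ \alpha(G)=\alpha\big\}=
\begin{cases}
\alpha,&\text{if }r\ge\alpha-1,\\
\infty,&\text{if }r\le\alpha-2 .
\end{cases}
\]
The same holds for $\nu^{(r)}$.
\end{cor}

\begin{proof}
The first case is Theorem~\ref{thm:main}. For the second, let $q\to\infty$ in
Theorem~\ref{thm:sharp} and use monotonicity in $r$.
\end{proof}

\section{Conclusion}\label{sect:concl}

The zeros of $p_\alpha$ force the blocks of an exact certificate into faces of
the semidefinite cone. One ray from each face is enough to solve the SDP, with
multipliers given by a simple recursion. This proves the de Klerk--Pasechnik
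conjecture. Corollary~\ref{cor:final} shows that the conjectured level is
optimal for every $\alpha$, and that no earlier level gives a bound depending
on $\alpha$ alone.

We have not tried to optimize the exponent in Theorem~\ref{thm:sharp}. Our
estimate gives $\vartheta^{(\alpha-2)}>\alpha$ once $q>(14\alpha)^{2\alpha}$,
and so yields examples with $\alpha^{O(\alpha^2)}$ nodes. We do not know how
small a graph that needs all $\alpha-1$ levels of \eqref{eq:theta} can be.

\begin{thebibliography}{99}

\bibitem{AJT} V.L. Alev, F.G. Jeronimo, and M. Tulsiani.
Approximating constraint satisfaction problems on high-dimensional expanders.
In \emph{Proc. 60th IEEE FOCS}, 2019.

\bibitem{Alon} N. Alon.
Explicit Ramsey graphs and orthonormal labelings.
\emph{Electron. J. Combin.}, 1:R12, 1994.

\bibitem{AK} N. Alon and M. Krivelevich.
Constructive bounds for a Ramsey-type problem.
\emph{Graphs Combin.}, 13:217--225, 1997.

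\bibitem{BIP} A. Bishnoi, F. Ihringer, and V. Pepe.
A construction for clique-free pseudorandom graphs.
\emph{Combinatorica}, 40:307--314, 2020.

\bibitem{dKP} E. de Klerk and D.V. Pasechnik.
Approximation of the stability number of a graph via copositive programming.
\emph{SIAM J. Optim.}, 12:875--892, 2002.

\bibitem{DD} Y. Dikstein and I. Dinur.
Agreement testing theorems on layered set systems.
In \emph{Proc. 60th IEEE FOCS}, 2019.

\bibitem{FK} U. Feige and R. Krauthgamer.
The probable value of the Lov\'asz--Schrijver relaxations for maximum
independent set.
\emph{SIAM J. Comput.}, 32:345--370, 2003.

\bibitem{GL} N. Gvozdenovi\'c and M. Laurent.
Semidefinite bounds for the stability number of a graph via sums of squares of
polynomials.
\emph{Math. Program.}, 110:145--173, 2007.

\bibitem{KW} N. Krislock and H. Wolkowicz.
Explicit sensor network localization using semidefinite representations and
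facial reductions.
\emph{SIAM J. Optim.}, 20:2679--2708, 2010. arXiv:1002.0013.

\bibitem{Lau} M. Laurent.
A comparison of the Sherali--Adams, Lov\'asz--Schrijver, and Lasserre
relaxations for 0--1 programming.
\emph{Math. Oper. Res.}, 28:470--496, 2003.

\bibitem{LV1} M. Laurent and L.F. Vargas.
Finite convergence of sum-of-squares hierarchies for the stability number of a
graph.
\emph{SIAM J. Optim.}, 32:491--518, 2022.

\bibitem{LV2} M. Laurent and L.F. Vargas.
Exactness of Parrilo's conic approximations for copositive matrices and
associated low order bounds for the stability number of a graph.
\emph{Math. Oper. Res.}, 48:1017--1043, 2023.

\bibitem{LN} R. Lidl and H. Niederreiter.
\emph{Finite Fields}. Cambridge University Press, second edition, 1997.

\bibitem{LS} L. Lov\'asz and A. Schrijver.
Cones of matrices and set-functions and 0--1 optimization.
\emph{SIAM J. Optim.}, 1:166--190, 1991.

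\bibitem{MPW} R. Meka, A. Potechin, and A. Wigderson.
Sum-of-squares lower bounds for planted clique.
In \emph{Proc. 47th ACM STOC}, 2015.

\bibitem{MM} J.W. Moon and L. Moser.
On a problem of Tur\'an.
\emph{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.}, 7:283--286, 1962.

\bibitem{MS} T.S. Motzkin and E.G. Straus.
Maxima for graphs and a new proof of a theorem of Tur\'an.
\emph{Canad. J. Math.}, 17:533--540, 1965.

\bibitem{Par} P.A. Parrilo.
\emph{Structured Semidefinite Programs and Semialgebraic Geometry Methods in
Robustness and Optimization}. PhD thesis, California Institute of Technology,
2000.

\bibitem{PVZ} J. Pe\~na, J. Vera, and L.F. Zuluaga.
Computing the stability number of a graph via linear and semidefinite
programming.
\emph{SIAM J. Optim.}, 18:87--105, 2007.

\bibitem{Sch} A. Schrijver.
A comparison of the Delsarte and Lov\'asz bounds.
\emph{IEEE Trans. Inform. Theory}, 25:425--429, 1979.

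\bibitem{SV} M. Schweighofer and L.F. Vargas.
Sum-of-squares certificates for copositivity via test states.
\emph{SIAM J. Appl. Algebra Geom.}, 8, 2024.

\bibitem{VVD} L.F. Vargas, J.C. Vera, and P.J.C. Dickinson.
Low degree sum-of-squares bounds for the stability number: a copositive
approach. Preprint, 2025.

\bibitem{ZVP} L.F. Zuluaga, J. Vera, and J. Pe\~na.
LMI approximations for cones of positive semidefinite forms.
\emph{SIAM J. Optim.}, 16:1076--1091, 2006.

\end{thebibliography}

\end{document}
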